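\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\diam}{\operatorname{diam}}

\title{Spectral partitions of a graph with an excluded minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compare the $k$-th Laplace eigenvalue $\lambda_k$ of a finite graph, with arbitrary edge weights and an arbitrary measure, to the smallest energy $\cL_k$ of a family of $k$ disjoint subdomains. If the graph has no $K_h$ minor, then $\lambda_k\le \cL_k\le C\lambda_k\log h$ for all $k$. In particular, every weighted planar graph contains $k$ disjoint sets of conductance $O(\sqrt{\lambda_k})$. Earlier bounds either used an eigenvalue of higher index or lost a factor growing with $k$.

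The main step, based on an optimization over densities, converts the loss of a constant factor in the index into the loss of a constant factor in the energy. We also treat closed surfaces of bounded genus, and show that a class of graphs admits a uniform comparison of $\cL_k$ and $\lambda_k$ only if it excludes a minor.
\end{abstract}

\maketitle

\section{Introduction}

Let $0=\lambda_1\le\lambda_2\le\dots$ be the Laplace eigenvalues of a compact manifold or a finite weighted graph. Any $k$ disjoint subdomains give an upper bound for $\lambda_k$, and the best bound of this kind is the \emph{minimal partition energy}
\[
	\cL_k=\inf_{\Omega_1,\dots,\Omega_k}\ \max_i\ \lambda_1(\Omega_i).
\]
Here $\lambda_1(\Omega)$ is the lowest Dirichlet eigenvalue, and on a graph the subdomains may end in the interior of edges. Minimal partitions have been studied on domains~\cite{hht}, metric graphs~\cite{kklm} and discrete graphs~\cite{djm,hkmp}. We are interested in reverse estimates
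\begin{equation}\label{eq:Reverse}
	\cL_k\le\kappa\,\lambda_k .
\end{equation}
For the normalized Laplacian of a graph, \eqref{eq:Reverse} implies the \emph{higher-order Cheeger inequality} $\phi_k\le\sqrt{2\kappa\lambda_k}$, where $\phi_k$ is the least possible maximal conductance of $k$ disjoint vertex sets.

Miclo showed that $\cL_k=\lambda_k$ on trees and conjectured that \eqref{eq:Reverse} holds on all graphs with $\kappa$ depending only on $k$~\cite{miclo08}. For cycles, an absolute constant was obtained in~\cite{djm}. Lee, Oveis Gharan and Trevisan proved the conjecture with $\kappa=O(k^6)$~\cite{lot}, and Miclo extended this to manifolds~\cite{miclo15}. Much better constants are available if the index is doubled. Namely, by~\cite[Theorem~1.2]{lot} (see also~\cite{lrtv}),
\begin{align}
	\phi_k&\le C\sqrt{\lambda_{2k}\log (k+1)} &&\text{for all graphs},\label{eq:LOT1}\\
	\phi_k&\le C\sqrt{\lambda_{2k}} &&\text{for planar graphs}.\label{eq:LOT2}
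\end{align}
For graphs without a $K_h$ minor, \eqref{eq:LOT2} holds with an additional factor $h^2$. This factor drops to $\log h$ if one inserts the padded decompositions of Conroy and Filtser~\cite{cf} into the proof.

The index matters, since $\lambda_{k+1}/\lambda_k$ can be arbitrarily large even on a path. Recently, Li proved that \eqref{eq:LOT1} remains true with $\lambda_k$ in place of $\lambda_{2k}$~\cite{li}. The logarithm is necessary for general graphs. To our knowledge, it has remained open whether the index can also be lowered in \eqref{eq:LOT2}, that is, whether planar graphs satisfy a higher-order Cheeger inequality with no loss depending on $k$. In this paper we answer this question affirmatively.

\smallskip

We work in the setting of Naderi and Nicolussi~\cite{nn}, who fix the energy form $q(f)=\int_G|f'|^2\,dx$ of a metric graph $G$ and regard the measure $\mu$ defining the $L^2$-space as the variable. This covers discrete Laplacians, Kirchhoff Laplacians and Dirichlet-to-Neumann operators at once. (The use of metric graphs for nodal domains of discrete Laplacians goes back to Friedman~\cite{friedman}.) They prove that the first non-zero eigenvalue is minimized by a measure with a single atom in each of two nodal domains. They also identify the minimum with a variational problem under a constraint on the supremum norm, and with a partition problem for two sets~\cite[Section~5]{nn}.

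\subsection*{Removing the loss in the index}
In our problem the measure is prescribed and cannot be collapsed to points. Instead, we optimize over densities $v^2\le1$. The outcome is an alternative for every subdomain: either it splits into two parts of comparable energy, or it carries a measure $v^2\mu$ which acts on functions of small energy like a single atom. Removing such an approximate atom costs one eigenvalue. The key point is that the accompanying errors add up to at most a constant factor, however many atoms are removed.

This leads to our first main result, Theorem~\ref{thm:Transfer}, which holds on every graph. If, in all subdomains, $d$ small eigenvalues yield a fixed proportion of $d$ disjoint sets of small energy, then $k$ small eigenvalues yield exactly $k$ such sets.

\subsection*{Graphs with an excluded minor}
Our second main result, Theorem~\ref{thm:Main}, states that
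\[
	\lambda_k\le\cL_k\le C\lambda_k\log h\qquad\text{for all } k
\]
on every graph without a $K_h$ minor, for all edge lengths and all measures. Consequently (Theorem~\ref{thm:Cheeger}),
\begin{equation}\label{eq:IntroCheeger}
	\phi_k\le C\sqrt{\lambda_k\log h}.
\end{equation}
Planar graphs correspond to $h=5$. The dependence on $h$ in \eqref{eq:IntroCheeger} improves on the bounds above even if $\lambda_k$ is replaced by $\lambda_{2k}$. This gain comes from using a separator theorem instead of padded decompositions. For closed orientable surfaces of genus $g$, we deduce that $\cL_k\le C\lambda_k\log(g+2)$ for every Riemannian metric (Theorem~\ref{thm:Surfaces}).

Conversely, if \eqref{eq:Reverse} holds on a class of graphs with one constant for all $k$, all edge lengths and all measures, then the class excludes a minor (Theorem~\ref{thm:Converse}). We do not determine the exact growth of the best constant in $h$, which lies between $\log\log h$ and $\log h$. Our absolute constants are large, and we have not tried to optimize them.

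\subsection*{Structure of the paper}
Section~\ref{sec:Prelim} fixes the setting. In Section~\ref{sec:Index}, we construct approximate atoms and remove the loss in the index. Section~\ref{sec:Minor} treats graphs with an excluded minor. Cheeger inequalities, surfaces and the converse statement are the subject of Section~\ref{sec:Further}. The separator theorem is proved in Appendix~\ref{sec:Separator}.

\section{Preliminaries}\label{sec:Prelim}

We collect the necessary facts on eigenvalues and partitions. The letters $C$ and $c$ denote positive absolute constants, which may change from line to line.

\subsection{Metric graphs with measures}
Let $\Gamma=(V,E)$ be a finite graph without isolated vertices, not necessarily connected. It \emph{has a $K_h$ minor} if it contains $h$ disjoint connected vertex sets, any two of which are joined by an edge. For $h\ge4$, the absence of a $K_h$ minor is preserved under subdividing edges and taking subgraphs.

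Given edge lengths $\ell\colon E\to(0,\infty)$, let $G$ be the metric graph in which each edge $e$ is an interval of length $\ell(e)$. The space $H^1(G)$ consists of the continuous, edgewise $H^1$ real functions, and
\[
	q(f,g):=\int_G f'g'\,dx,\qquad q(f):=q(f,f).
\]
We use the following standard facts. The space $H^1(G)$ is an algebra, embeds compactly into $C(G)$ and is stable under composition with Lipschitz functions. The map $f\mapsto f_+:=\max\{f,0\}$ is continuous on it. Finally, $f'=g'$ almost everywhere on $\{f=g\}$, and in particular $q(|f|)=q(f)$.

Fix a finite Borel measure $\mu$ on $G$ and put
\[
	\|f\|^2:=\int_G f^2\,d\mu,\qquad Q_t(f,g):=t\int_G fg\,d\mu-q(f,g),\qquad Q_t(f):=Q_t(f,f).
\]
For an open set $\Omega\subset G$, let $H^1_0(\Omega)$ be the space of all $f\in H^1(G)$ vanishing outside $\Omega$.

\begin{defn}
For $k\ge1$, the \emph{$k$-th eigenvalue} $\lambda_k(\Omega)\in[0,\infty]$ is the infimum of all $t>0$ such that $Q_t$ is positive definite on some $k$-dimensional subspace of $H^1_0(\Omega)$.
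\end{defn}

Such a subspace exists if and only if $t>\lambda_k(\Omega)$. By the min-max principle, the numbers $\lambda_k(G)$ are the eigenvalues of the Laplacian $H_\mu$ of~\cite{nn}. Note that our enumeration starts at $1$, while the one in~\cite{nn} starts at $0$.

\begin{ex}[Discrete Laplacians]\label{ex:Discrete}
Given positive weights $w$ on $E$ and $m$ on $V$, take $\ell=1/w$ and $\mu=\sum_v m(v)\delta_v$. Then
\[
	\sum_{e=uv}w(e)\,(f(u)-f(v))^2\le q(f),\qquad f\in H^1(G),
\]
with equality for edgewise linear $f$. Hence $\lambda_k(G)$ is the $k$-th eigenvalue of the discrete Laplacian with weights $w$ and $m$. The choice $m(v)=\sum_{e\sim v}w(e)$ gives the normalized Laplacian.
\end{ex}

\subsection{Spectral partitions}
For an open set $\Omega\subset G$, define
\[
	\cL_k(\Omega):=\inf\Big\{\max_{1\le i\le k}\lambda_1(\Omega_i)\;\Big|\;\Omega_1,\dots,\Omega_k\subset\Omega\text{ open and pairwise disjoint}\Big\}.
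\]
The next lemma is classical for domains, see~\cite{hht}. Its counterpart for optimal measures appears in~\cite[Section~5.3]{nn}.

\begin{lem}\label{lem:Two}
We have $\lambda_k(\Omega)\le\cL_k(\Omega)$ for all $k$, and $\lambda_2(\Omega)=\cL_2(\Omega)$.
\end{lem}
\begin{proof}
If $\Omega_i$ and $\Omega_j$ are disjoint, then $H^1_0(\Omega_i)$ and $H^1_0(\Omega_j)$ are $Q_t$-orthogonal. This gives the inequality. Now let $Q_t$ be positive definite on a two-dimensional subspace of $H^1_0(\Omega)$, and write $f_-:=(-f)_+$. The function $f\mapsto Q_t(f_+)-Q_t(f_-)$ is odd and continuous, so it vanishes at some $f\neq0$ in this subspace. Then $Q_t(f_+)=Q_t(f_-)=Q_t(f)/2>0$. Thus both $\{f>0\}$ and $\{f<0\}$ have first eigenvalue below $t$.
\end{proof}

\section{Removing the loss in the index}\label{sec:Index}

In this section, $G$ and $\mu$ are arbitrary. Our aim is the following result.

\begin{thm}\label{thm:Transfer}
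Let $K\ge1$ and let $m\ge1$ be an integer. Suppose that
\begin{equation}\label{eq:Hypothesis}
	\cL_{\lceil d/2^m\rceil}(D)\le K\lambda_d(D)\qquad\text{for all open $D\subset G$ and all $d\ge1$}.
\end{equation}
Then $\cL_k(\Omega)\le 25\cdot48^m K\lambda_k(\Omega)$ for all open $\Omega\subset G$ and all $k\ge1$.
\end{thm}

The proof requires three lemmas.

\subsection{Optimal densities}
A ground state may have a maximum far above its typical values. We replace it by the solution of a variational problem with a constraint on the supremum norm.

\begin{lem}\label{lem:Density}
Let $\lambda_1(\Omega)<t$. Then there exists $v\in H^1_0(\Omega)$ with $0\le v\le1$ such that
\begin{equation}\label{eq:Top}
	q(v)<48t\,\big\|(v-\tfrac12)_+\big\|^2
\end{equation}
and
\begin{equation}\label{eq:Subsolution}
	q(vf)\le\int_G v^2|f'|^2\,dx+24t\,\|vf\|^2\qquad\text{for all } f\in H^1(G).
\end{equation}
\end{lem}
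\begin{proof}
We begin with Maz'ya's truncation argument~\cite{mazya}. Choose $u\ge0$ in $H^1_0(\Omega)$ with $q(u)<t\|u\|^2$, and set $u_j:=\min\{1,(2^{-j}u-1)_+\}$ for $j\in\Z$. Then
\[
	\sum_j4^jq(u_j)=q(u),\qquad
	\sum_j4^j\mu(\{u_j=1\})=\int_G\ \sum_{j\colon 2^{j+1}\le u}4^j\,d\mu\ge\frac{\|u\|^2}{12}.
\]
Hence, for some $j$,
\begin{equation}\label{eq:Capacity}
	q(u_j)<12t\,\mu(\{u_j=1\}).
\end{equation}

Now maximize
\[
	J(v):=48t\,\big\|(v-\tfrac12)_+\big\|^2-q(v)
\]
over all $v\in H^1_0(\Omega)$ with $0\le v\le1$. A maximizing sequence is bounded in $H^1(G)$, so a subsequence converges weakly and uniformly, and its limit $v$ is a maximizer. By \eqref{eq:Capacity}, we have $J(v)\ge J(u_j)>0$, which is \eqref{eq:Top}.

For $f\in H^1(G)$ and small $s\ge0$, the function $v(1-sf^2)$ is a competitor. Differentiating $J$ at $s=0$ and using $(v-\frac12)_+\le v/2$, we get
\[
	q(v,vf^2)\le48t\int_G(v-\tfrac12)_+\,vf^2\,d\mu\le24t\,\|vf\|^2.
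\]
Since $q(vf)=\int_Gv^2|f'|^2dx+q(v,vf^2)$ by the product rule, \eqref{eq:Subsolution} follows.
\end{proof}

\subsection{Approximate atoms}
A Dirac measure $\delta_x$ does not see the functions which satisfy the single linear condition $f(x)=0$. We ask for a quantitative version of this property for the measure $v^2\mu$.

\begin{defn}
A function $v\in H^1(G)$ with $0\le v\le1$ is an \emph{approximate atom of level $t>0$} if $\lambda_1(\{v>\frac12\})<48t$ and there is a linear functional $\xi$ on $H^1(G)$ such that
\begin{equation}\label{eq:Atom}
	48t\,\|vf\|^2\le q(vf)\le2\int_Gv^2|f'|^2\,dx\qquad\text{for all } f\in\ker\xi.
\end{equation}
\end{defn}

The weight $v^2$ on the right of \eqref{eq:Atom} will allow us to sum these inequalities over many atoms.

\begin{lem}\label{lem:Atom}
If $\lambda_1(\Omega)<t$ and $\lambda_2(\Omega)\ge48t$, then $H^1_0(\Omega)$ contains an approximate atom of level $t$.
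\end{lem}
\begin{proof}
Take $v$ from Lemma~\ref{lem:Density}. By \eqref{eq:Top}, the form $Q:=Q_{48t}$ is positive at both $v$ and $(v-\frac12)_+$. The latter shows that $\lambda_1(\{v>\frac12\})<48t$.

Put $\xi(f):=Q(vf,v)$ and let $\xi(f)=0$. If $Q(vf)>0$, then $v$ and $vf$ would span a two-dimensional subspace of $H^1_0(\Omega)$ on which $Q$ is positive definite, contrary to $\lambda_2(\Omega)\ge48t$. Thus $48t\|vf\|^2\le q(vf)$. Inserting this into \eqref{eq:Subsolution} gives the second inequality in \eqref{eq:Atom}.
\end{proof}

We now keep splitting a set until a spectral gap appears, in the spirit of expander decompositions (compare~\cite{ot}).

\begin{lem}\label{lem:Alternative}
Let $\lambda_1(\Omega)<t$ and $m\ge1$. If $H^1_0(\Omega)$ contains no approximate atom with level in $[t,48^{m-1}t]$, then $\cL_{2^m}(\Omega)<48^mt$.
\end{lem}
\begin{proof}
Suppose that $0\le j<m$ and that $\Omega$ contains $2^j$ disjoint open sets with first eigenvalue below $48^jt$. By Lemma~\ref{lem:Atom}, each of them has second eigenvalue below $48^{j+1}t$. By Lemma~\ref{lem:Two}, each contains two disjoint open sets with first eigenvalue below $48^{j+1}t$. The claim follows by induction.
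\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Transfer}]
We may assume that $\lambda_k(\Omega)<\infty$. Fix $\lambda>\lambda_k(\Omega)$ and set $t:=25K\lambda$. It suffices to find $k$ disjoint open subsets of $\Omega$ with first eigenvalue below $48^mt$.

Consider sequences $v_1,\dots,v_p$ of approximate atoms with levels in $[t,48^{m-1}t]$ such that $v_i\in H^1_0(D_{i-1})$ for all $i$, where
\[
	D_i:=\Big\{x\in\Omega\;\Big|\;\sum_{j\le i}v_j(x)^2<\frac14\Big\},\qquad D_0=\Omega.
\]
Choose such a sequence with $p\in\{0,\dots,k\}$ maximal. If $v_i(x)>\frac12$, then $x\notin D_j$ for $j\ge i$, so all later atoms vanish at $x$. Therefore the open sets
\begin{equation}\label{eq:Disjoint}
	\{v_1>\tfrac12\},\ \dots,\ \{v_p>\tfrac12\},\ D_p
\end{equation}
are pairwise disjoint. The first $p$ of them have first eigenvalue below $48^mt$. We may thus assume that $d:=k-p\ge1$.

We claim that
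\begin{equation}\label{eq:Remainder}
	\lambda_d(D_p)<25\lambda.
\end{equation}
Put $\varrho:=(\sum_iv_i^2)^{1/2}\in H^1(G)$. If $i$ is the last index with $v_i(x)\neq0$, then $x\in D_{i-1}$. Hence
\[
	\varrho^2\le\tfrac14+1=\tfrac54\qquad\text{on } G,
\]
regardless of the size of $p$. Take a $k$-dimensional subspace of $H^1_0(\Omega)$ on which $Q_\lambda$ is positive definite, and intersect it with the kernels of the $p$ functionals belonging to the atoms. The resulting space $U$ has dimension at least $d$. For $f\in U$, the function $\varrho|f|$ is the Euclidean norm of the vector $(v_if)_i$. Summing \eqref{eq:Atom} over the atoms, we obtain
\[
	q(\varrho|f|)\le\sum_iq(v_if)\le\frac52\,q(f),\qquad
	\|\varrho f\|^2\le\frac{5}{96t}\,q(f)\le\frac{1}{400}\|f\|^2.
\]
The linear map $Sf:=(1-2\varrho)_+f$ takes $U$ into $H^1_0(D_p)$. Since $|Sf|=(|f|-2\varrho|f|)_+$, the triangle inequality gives
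\[
	q(Sf)\le(1+\sqrt{10})^2q(f)\le18\lambda\|f\|^2,\qquad
	\|Sf\|\ge\|f\|-2\|\varrho f\|\ge\frac9{10}\|f\|.
\]
Thus $S$ is injective on $U$ and $Q_{25\lambda}$ is positive definite on $S(U)$. This proves \eqref{eq:Remainder}.

By \eqref{eq:Hypothesis} and \eqref{eq:Remainder}, the set $D_p$ contains $\lceil d/2^m\rceil$ disjoint open sets with first eigenvalue below $t$. By the maximality of $p$, Lemma~\ref{lem:Alternative} applies to each of them. Hence $D_p$ contains at least $d$ disjoint open sets with first eigenvalue below $48^mt$. Together with the first $p$ sets in \eqref{eq:Disjoint}, they form the required family.
\end{proof}

\section{Graphs with an excluded minor}\label{sec:Minor}

Throughout this section, $h\ge4$ and $G$ is a metric graph whose underlying graph has no $K_h$ minor. The measure $\mu$ is arbitrary.

\begin{thm}\label{thm:Main}
There is an absolute constant $C$ such that
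\[
	\lambda_k(\Omega)\le\cL_k(\Omega)\le C\lambda_k(\Omega)\log h
\]
for all open $\Omega\subset G$ and all $k\ge1$.
\end{thm}

In view of Theorem~\ref{thm:Transfer}, we only have to produce a fixed proportion of the sets.

\begin{prop}\label{prop:Proportion}
For all open $D\subset G$ and all $d\ge1$,
\[
	\cL_{\lceil d/2^{13}\rceil}(D)\le C\lambda_d(D)\log h.
\]
\end{prop}

We will first cut $D$, at constant cost, into pieces which each account for at most $h^{O(1)}$ of the $d$ eigenvalues. A Gaussian rounding then subdivides these pieces at cost $O(\log h)$.

\subsection{The spectral embedding}
As in~\cite{lot}, we work with the radial projection of a spectral embedding. Assume that $\lambda_d(D)<\lambda<\infty$. Choose functions $f_1,\dots,f_d\in H^1_0(D)$ which are orthonormal in $L^2(G,\mu)$ and satisfy $q(f_i)<\lambda$. Set
\[
	F:=(f_1,\dots,f_d),\qquad R:=|F|,\qquad \Theta:=F/R\quad\text{on }\{R>0\}.
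\]
Since $\|R\|^2=d$, there is $\varepsilon>0$ such that $\rho:=(R-\varepsilon)_+$ satisfies $\|\rho\|^2\ge d/2$. Consider the measure $\sigma:=\rho^2\mu$. For every unit vector $\theta\in\R^d$ we have $\int_G\langle F,\theta\rangle^2d\mu=1$. As $|\Theta-\theta|\le1$ implies $\langle\Theta,\theta\rangle\ge\frac12$, it follows that
\begin{equation}\label{eq:Caps}
	\sigma(\{|\Theta-\theta|\le1\})\le4.
\end{equation}

Almost everywhere on $\{R>0\}$, we have $|F'|^2=|R'|^2+R^2|\Theta'|^2$. We can therefore subdivide $G$ so finely that every closed edge $e$ meeting $\{R\ge\varepsilon\}$ lies in $\{R\ge\varepsilon/2\}$ and satisfies $5\int_e|\Theta'|\,dx\le\frac18$. Let $G'$ be the union of these edges. Then
\begin{equation}\label{eq:Energy}
	\int_{G'}\big(|\rho'|^2+\rho^2|\Theta'|^2\big)\,dx\le d\lambda.
\end{equation}
The function $\rho$ vanishes on all other closed edges. Hence, for $f\in H^1(G')$, the product $\rho f$ extends by zero to an element of $H^1_0(D)$.

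\subsection{Two families of cutoff functions}
Put $M_h:=(600h^2)^6$. The excluded minor enters only through the next lemma.

\begin{lem}\label{lem:Pieces}
There are finitely many Borel sets $A_a\subset G'$ and functions $\chi_a\in H^1(G')$ with values in $[0,1]$ such that:
\begin{itemize}
\item[(i)] the sets $\{\chi_a>0\}$ are pairwise disjoint and $\chi_a=1$ on $A_a$;
\item[(ii)] $\sum_a|\chi_a'|^2\le1600\,|\Theta'|^2$ almost everywhere;
\item[(iii)] $\sigma(A_a)\le4M_h$ for all $a$, and $\sum_a\sigma(A_a)\ge d/4$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\delta$ be the path pseudometric on $G'$ with length element $5|\Theta'|\,dx$, which is infinite between different components. Then $|\Theta(x)-\Theta(y)|\le\delta(x,y)/5$. Let $\pi$ be a map which fixes the vertices of $G'$ and sends the interior of each edge to one of its endpoints, so that $\delta(x,\pi(x))\le\frac18$. Define a measure on the vertices by $\nu(S):=\frac14\sigma(\pi^{-1}(S))$.

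If $o$ is a vertex and $\delta(\pi(x),o)\le4$, then $|\Theta(x)-\Theta(o)|\le1$. By \eqref{eq:Caps}, every ball of radius $4$ has $\nu$-mass at most $1$. Theorem~\ref{thm:Separator} therefore provides vertex sets $S_a$, at pairwise distance greater than $1$, with $\nu(S_a)\le M_h$ and $\sum_a\nu(S_a)\ge\sigma(G)/8$. Set
\[
	A_a:=\pi^{-1}(S_a),\qquad \chi_a:=\min\big\{1,\,(2-8\,\delta(\cdot,S_a))_+\big\}.
\]
Then (i) and (iii) hold. On each edge, $\chi_a$ is absolutely continuous with $|\chi_a'|\le40|\Theta'|$. Since $\chi_a'=0$ almost everywhere on $\{\chi_a=0\}$, we also get (ii).
\end{proof}

The second family is a smooth variant of the Gaussian rounding in~\cite{lrtv}.

\begin{lem}\label{lem:Gauss}
Let $\tau\ge10$. There are random functions $\zeta_1,\dots,\zeta_n\in H^1(G')$ with values in $[0,1]$ such that the sets $\{\zeta_i>0\}$ are pairwise disjoint and:
\begin{itemize}
\item[(i)] $\EE\sum_i\zeta_i(x)^2\ge\frac1{12}$ for all $x$;
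\item[(ii)] $\EE\sum_i|\zeta_i'(x)|^2\le2\tau^2|\Theta'(x)|^2$ for almost all $x$;
\item[(iii)] $\EE\sum_i\zeta_i(x)^2\zeta_i(y)^2\le e^{-\tau^2/6}$ whenever $|\Theta(x)-\Theta(y)|>1$.
\end{itemize}
\end{lem}
\begin{proof}
Let $\Psi(s)$ be the probability that a standard Gaussian exceeds $s$. For $s>0$, the function $\sqrt{2\pi}\,e^{s^2/2}\Psi(s)$ is decreasing and lies between $s/(1+s^2)$ and $1/s$. With $p:=\Psi(\tau)$, this gives
\[
	\Psi(\tau+1/\tau)\ge p/3,\qquad \Psi(2\tau/\sqrt3)\le e^{-\tau^2/6}p.
\]
Put $n:=\lceil1/(2p)\rceil$, so that $\frac12\le np\le1$ and $(1-p)^{n-1}\ge\frac12$. For independent standard Gaussian vectors $g_1,\dots,g_n\in\R^d$, define
\[
	Z_i:=\langle g_i,\Theta\rangle,\qquad
	Y_i:=\max\Big\{\tau,\max_{j\ne i}Z_j\Big\},\qquad
	\zeta_i:=\min\{1,\tau(Z_i-Y_i)_+\}.
\]
At each point, at most one $\zeta_i$ is positive.

For fixed $x$, the $Z_i(x)$ are independent standard Gaussians. We have $\zeta_i(x)=1$ if $Z_i(x)\ge\tau+1/\tau$ and $Z_j(x)\le\tau$ for all $j\neq i$. This event has probability at least $p/6$, which proves (i).

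Almost everywhere on $\{\zeta_i>0\}$, we have $Z_i>\tau$ and $|\zeta_i'|\le\tau|Z_i'-Y_i'|$. Moreover, $Y_i'$ equals either $0$ or $Z_j'$ for some $j\neq i$ with $Z_j>\tau$. Hence
\[
	\sum_i|\zeta_i'|^2\le2\tau^2\sum_j|Z_j'|^2\,\mathbf 1_{\{Z_j>\tau\}}\qquad\text{almost everywhere}.
\]
Since $\Theta'(x)\perp\Theta(x)$, the variables $Z_j'(x)$ and $Z_j(x)$ are independent. The right side thus has expectation $2\tau^2np\,|\Theta'|^2$, and (ii) follows.

Finally, if $|\Theta(x)-\Theta(y)|>1$, then $Z_i(x)+Z_i(y)$ has variance less than $3$. It exceeds $2\tau$ whenever $\zeta_i(x)\zeta_i(y)>0$. So the sum in (iii) has expectation at most $n\Psi(2\tau/\sqrt3)\le e^{-\tau^2/6}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Proportion}]
Choose $\tau^2:=6\log(4M_h)$, so that $320\le\tau^2\le C\log h$. Define
\[
	u_{a,i}:=\rho\,\chi_a\zeta_i\in H^1_0(D),\qquad
	s_{a,i}:=\int_{A_a}\zeta_i^2\,d\sigma\le\|u_{a,i}\|^2,\qquad
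	\Sigma:=\sum_a\sigma(A_a)\ge\frac d4.
\]
The sets $\{u_{a,i}>0\}$ are pairwise disjoint open subsets of $D$. By Lemma~\ref{lem:Gauss}(i),
\[
	\EE\sum_{a,i}s_{a,i}\ge\frac{\Sigma}{12}.
\]
Next, write $s_{a,i}^2$ as an integral over $A_a\times A_a$. For pairs with $|\Theta(x)-\Theta(y)|\le1$ we use \eqref{eq:Caps} and $\sum_i\zeta_i^2\le1$, and for the remaining pairs Lemma~\ref{lem:Gauss}(iii). This yields
\[
	\EE\sum_{a,i}s_{a,i}^2\le\sum_a\sigma(A_a)\big(4+4M_he^{-\tau^2/6}\big)=5\Sigma.
\]
By the product rule, part (ii) of both lemmas and \eqref{eq:Energy},
\[
	\EE\sum_{a,i}q(u_{a,i})\le3\int_{G'}\Big(|\rho'|^2+(1600+2\tau^2)\rho^2|\Theta'|^2\Big)dx\le21\tau^2d\lambda\le84\tau^2\lambda\Sigma.
\]
Set $t:=36\cdot84\,\tau^2\lambda$. The three estimates show that, for some outcome,
\[
	\sum_{a,i}\Big(s_{a,i}-\frac{s_{a,i}^2}{180}-\frac{q(u_{a,i})}{t}\Big)\ge\frac{\Sigma}{36}\ge\frac d{144}.
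\]
Each summand is at most $45$, so at least $d/6480\ge d/2^{13}$ of them are positive. A positive summand gives $q(u_{a,i})<t\|u_{a,i}\|^2$, and hence $\lambda_1(\{u_{a,i}>0\})<t$. It remains to let $\lambda$ decrease to $\lambda_d(D)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
The lower bound is contained in Lemma~\ref{lem:Two}. For the upper bound, combine Proposition~\ref{prop:Proportion} with Theorem~\ref{thm:Transfer} for $m=13$.
\end{proof}

\begin{rmk}
For a closed set $A\subset\Omega$, the effective resistance $r(A,\Omega^c)$ is the reciprocal of $\min\{q(f)\mid f\in H^1_0(\Omega),\ f=1\text{ on }A\}$. By \eqref{eq:Capacity},
\[
	\lambda_1(\Omega)\le\inf_{\mu(A)>0}\frac1{\mu(A)\,r(A,\Omega^c)}\le12\lambda_1(\Omega).
\]
On a planar graph, Theorem~\ref{thm:Main} thus expresses every eigenvalue, up to an absolute constant, through masses and resistances. This may be compared with the resistance formula for the first optimal eigenvalue in~\cite[Section~5.2]{nn}.
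\end{rmk}

\section{Further consequences}\label{sec:Further}

We apply Theorem~\ref{thm:Main} to conductances and to surfaces, and then show that its hypothesis cannot be dropped.

\subsection{A higher-order Cheeger inequality}
Let $\Gamma=(V,E)$ carry positive edge weights $w$, and let $m(v)=\sum_{e\sim v}w(e)$. The \emph{conductance} of a non-empty set $S\subset V$ is $\phi(S):=w(\partial S)/m(S)$, where $\partial S$ is the set of edges between $S$ and $V\setminus S$. Let $\phi_k$ be the minimum of $\max_i\phi(S_i)$ over all families of $k$ disjoint non-empty sets.

\begin{thm}\label{thm:Cheeger}
Suppose that $\Gamma$ has no $K_h$ minor, $h\ge4$. Then the eigenvalues of its normalized Laplacian satisfy
\[
	\frac{\lambda_k}2\le\phi_k\le C\sqrt{\lambda_k\log h},\qquad 1\le k\le\#V.
\]
In particular, $\phi_k\le C\sqrt{\lambda_k}$ for all weighted planar graphs.
\end{thm}
\begin{proof}
The lower bound holds on every graph~\cite[Theorem~1.1]{lot}. Let $G$ and $\mu$ be as in Example~\ref{ex:Discrete} and let $t>\cL_k(G)$. Restricting test functions to $V$, we find $k$ non-zero functions on $V$ with disjoint supports and discrete Rayleigh quotients below $t$. By the Dirichlet version of Cheeger's inequality~\cite[Section~2.2]{lot}, the support of any such function contains a set of conductance at most $\sqrt{2t}$. Hence $\phi_k\le\sqrt{2\cL_k(G)}$, and Theorem~\ref{thm:Main} applies.
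\end{proof}

\subsection{Surfaces}
On a Riemannian surface $X$, we define $\lambda_k(X)$ and $\cL_k(X)$ in the same way, using the Dirichlet integral and the area measure.

\begin{thm}\label{thm:Surfaces}
Let $X$ be a closed, connected, orientable Riemannian surface of genus $g$. Then
\[
	\lambda_k(X)\le\cL_k(X)\le C\lambda_k(X)\log(g+2)\qquad\text{for all } k\ge1.
\]
\end{thm}
\begin{proof}
Only the upper bound for $k\ge2$ needs a proof. The surface has geodesic triangulations of arbitrarily small mesh in which all angles are at least $\pi/7$, see~\cite{cm}. For small mesh, each triangle $\Delta$ is $C$-bilipschitz to the Euclidean triangle with the same side lengths, by a map preserving arc length on the sides. In particular, its area is comparable to $(\diam\Delta)^2$. The barycentric coordinates $\beta_v$ form a Lipschitz partition of unity with $|\nabla\beta_v|\le C/\diam\Delta$ on $\Delta$.

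Let $G$ be the $1$-skeleton with unit edge lengths, and let $\mu$ give each vertex one third of the area of the adjacent triangles. By Euler's formula, $G$ has no $K_{4g+5}$ minor. As the mesh tends to zero, every smooth function $f$ satisfies
\[
	\sum_{e=uv}(f(u)-f(v))^2\le C\int_X|\nabla f|^2+o(1),\qquad
	\sum_v f(v)^2\mu(\{v\})=\int_Xf^2+o(1),
\]
uniformly on bounded subsets of the span of the first $k$ eigenfunctions. Since $\lambda_k(X)>0$, we get $\lambda_k(G)\le C\lambda_k(X)$ for small mesh. Theorem~\ref{thm:Main} then gives non-zero functions $f_1,\dots,f_k\ge0$ on the vertices, with disjoint supports $S_i$ and discrete Rayleigh quotients at most $C\lambda_k(X)\log(g+2)$. Put
\[
	u_i:=\Big(\sum_vf_i(v)\beta_v\Big)\Big(2\sum_{v\in S_i}\beta_v-1\Big)_+.
\]
The sets $\{u_i>0\}$ are disjoint. If all vertices of $\Delta$ lie in $S_i$, the second factor equals $1$ on $\Delta$. Otherwise $f_i$ vanishes at a vertex of $\Delta$, and the first factor is bounded by the oscillation of $f_i$ over the three vertices. In both cases, $|\nabla u_i|\diam\Delta$ is at most $C$ times this oscillation. Moreover, $u_i\ge\frac38f_i(v)$ where $\beta_v\ge\frac34$. Therefore
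\[
	\int_X|\nabla u_i|^2\le C\sum_{e=uv}(f_i(u)-f_i(v))^2,\qquad
	\int_Xu_i^2\ge c\sum_vf_i(v)^2\mu(\{v\}),
\]
and the claim follows.
\end{proof}

\subsection{A characterization via minors}
For a graph $\Gamma$, let $\kappa(\Gamma)$ be the smallest constant such that $\cL_k(G)\le\kappa(\Gamma)\lambda_k(G)$ for all $k$, all edge lengths and all measures. Let $\eta(\Gamma)\ge2$ be the \emph{Hadwiger number}, that is, the largest $h$ for which $\Gamma$ has a $K_h$ minor. Hypercubes, which already serve as examples in~\cite{lot}, show that the two invariants control each other.

\begin{thm}\label{thm:Converse}
For every graph $\Gamma$,
\[
	\tfrac12\log\log_2\eta(\Gamma)\le\kappa(\Gamma)\le C\log\eta(\Gamma).
\]
Thus $\kappa$ is bounded on a class of graphs if and only if the class excludes a minor.
\end{thm}
\begin{proof}
The upper bound is Theorem~\ref{thm:Main} with $h=\eta(\Gamma)+2$. For the lower bound, let $n:=\lfloor\log_2\eta(\Gamma)\rfloor$. For a function $\varphi$ on the hypercube $\{0,1\}^n$, let $\mathcal E(\varphi)$ be the sum of $(\varphi(x)-\varphi(y))^2$ over all edges $xy$. The affine functions form a space of dimension $n+1$ on which $\mathcal E(\varphi)\le2\sum_x\varphi(x)^2$. If $\sum_x\varphi(x)^2=1$, then the logarithmic Sobolev inequality~\cite{gross} and Jensen's inequality give
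\begin{equation}\label{eq:LSI}
	\mathcal E(\varphi)\ge\sum_x\varphi(x)^2\log\big(2^n\varphi(x)^2\big)\ge\log\frac{2^n}{\#\{\varphi\neq0\}}.
\end{equation}

Choose disjoint, connected and pairwise adjacent sets $B_x\subset V$ for $x\in\{0,1\}^n$. Fix vertices $b_x\in B_x$ and let $\mu:=\sum_x\delta_{b_x}$. For every edge $xy$ of the hypercube, give length $1$ to one edge between $B_x$ and $B_y$. Give length $\varepsilon$ to the edges inside the sets $B_x$, and length $1/\varepsilon$ to all remaining edges.

Extend an affine function by its value at $x$ on $B_x$, by zero on the other vertices, and linearly on edges. This shows that $\lambda_{n+1}(G)\le2+o(1)$ as $\varepsilon\to0$. On the other hand, any $f\in H^1(G)$ varies by at most $(\varepsilon\,\#V\,q(f))^{1/2}$ on each $B_x$. Hence $\varphi(x):=f(b_x)$ satisfies $\mathcal E(\varphi)\le(1+o(1))\,q(f)$, uniformly in $f$. Among $n+1$ disjoint sets, one contains at most $2^n/(n+1)$ of the points $b_x$. By \eqref{eq:LSI}, we get $\cL_{n+1}(G)\ge(1-o(1))\log(n+1)$. Thus $\kappa(\Gamma)\ge\frac12\log(n+1)$.
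\end{proof}

\appendix

\section{A separator theorem}\label{sec:Separator}

Let $H$ be a finite graph with vertex set $W$, non-negative edge lengths and no $K_h$ minor, $h\ge4$. Distances are lengths of shortest paths. We call a family of non-empty subsets of $W$ \emph{separated} if any two members have distance greater than $1$. A finite measure $\nu$ on $W$ is \emph{spread} if every closed ball of radius $4$ has mass at most $1$.

\begin{thm}\label{thm:Separator}
For every spread measure $\nu$, there is a separated family of total mass at least $\nu(W)/2$ whose members have mass at most $M_h=(600h^2)^6$.
\end{thm}

Statements of this type are obtained by iterating a separator theorem, as in~\cite{lt}. Here the pieces must be far apart rather than merely disconnected, which is close to the setting of~\cite{lee}. We give a direct proof of the version we need, adapting the arguments of Alon, Seymour and Thomas~\cite{ast} and of Plotkin, Rao and Smith~\cite{prs}.

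\begin{lem}\label{lem:Balanced}
Let $\nu$ be spread with $M:=\nu(W)\ge1$. Then there is a separated family of total mass at least $M-12h^2M^{2/3}$ whose members have mass at most $3M/4$.
\end{lem}
\begin{proof}
Put $\alpha:=M^{-1/3}$ and $b:=12M^{2/3}$. If $h^2b\ge M$, the empty family suffices. We may therefore assume that $hb\le M/4$.

For disjoint sets $Y,Z\subset W$, let $N_Y(Z)$ be the set of all $x\in Y$ joined to a vertex of $Z$ by a path of length at most $1$ whose other vertices lie in $Y$. This set can only shrink when $Y$ shrinks. It is empty if $Y$ and $Z$ are not adjacent, and $N_Y(Z\cup Z')=N_Y(Z)\cup N_Y(Z')$. Call a pair $(Y,\cT)$ \emph{admissible} if:
\begin{itemize}
\item[(a)] $Y\subset W$ and $\nu(Y)\ge M/4$;
\item[(b)] $\cT$ is a family of disjoint, connected and pairwise adjacent subsets of $W\setminus Y$;
\item[(c)] $\nu(N_Y(T))\le hb$ for all $T\in\cT$;
\item[(d)] $\nu(N_Y(Z))\le\alpha\,\nu(W\setminus Y)$, where $Z:=W\setminus(Y\cup\bigcup\cT)$.
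\end{itemize}
By (b), we have $\#\cT\le h-1$. The pair $(W,\varnothing)$ is admissible. Choose an admissible pair which minimizes first $\#Y$ and then $\#\cT$. Every $T\in\cT$ is adjacent to $Y$, since otherwise it could be dropped.

We claim that all components of the induced graph $H[Y]$ have mass at most $M/2$. Suppose not. A component of larger mass forms an admissible pair with $\cT$, so $H[Y]$ is connected and $\nu(Y)>M/2$. Fix $o\in Y$ and let $|x|$ be the distance from $o$ to $x$ within $H[Y]$. For $j\in\Z$, set
\[
	m_j:=\nu(\{x\in Y\mid |x|<j\}),\qquad \overline m_j:=\nu(Y)-m_j.
\]
We first show that
\begin{equation}\label{eq:Growth}
	m_{j+1}-m_{j-1}\ge\alpha\min\{m_j,\overline m_j\}\qquad\text{for all } j.
\end{equation}
If this fails for some $j$, then both $\{|x|<j\}$ and $\{|x|\ge j\}$ have positive mass. Let $Y'$ be the heavier of these two subsets of $Y$. The set $N_{Y'}(Y\setminus Y')$ lies in $\{j-1\le|x|<j+1\}$, so its mass is less than $\alpha\,\nu(Y\setminus Y')$. Then $(Y',\cT)$ is admissible, contradicting minimality.

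The indices $j$ with $1\le m_j\le\overline m_j$ are consecutive, and for them \eqref{eq:Growth} gives $m_{j+1}\ge(1+\alpha)m_{j-1}\ge2^\alpha m_{j-1}$. Hence there are at most $1+2\alpha^{-1}\log_2M$ of them. By symmetry, the same bound holds for the indices with $1\le\overline m_j\le m_j$. In the following sum, the indices with $m_j<1$ contribute at most $2$ in total, and those with $\overline m_j<1$ at most $1$. Therefore
\begin{equation}\label{eq:Layers}
	\sum_j\min\{1,m_{j+1}-m_j\}\le5+4M^{1/3}\log_2M\le b.
\end{equation}

Let $P$ be a shortest path in $H[Y]$ starting at $o$, possibly trivial, and let $P^+$ be the set of vertices at distance at most $1$ from $P$ within $H[Y]$. A vertex $x\in P^+$ with $j\le|x|<j+1$ is within distance $1$ of a vertex $y\in P$ with $j-1\le|y|<j+2$. Any two such vertices $y$ have distance at most $3$. So all these $x$ lie in one ball of radius $4$, and their mass is at most $\min\{1,m_{j+1}-m_j\}$. By \eqref{eq:Layers}, we get $\nu(P^+)\le b$.

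For each member of $\cT$, choose a shortest path in $H[Y]$ from $o$ to one of its neighbors in $Y$. Let $T^*$ consist of $o$ and the vertices of these paths, and put $Y':=Y\setminus T^*$. By the previous paragraph, $T^*\cup N_{Y'}(T^*)$ has mass at most $hb\le M/4$. The set $T^*$ is connected and adjacent to every member of $\cT$. Hence $(Y',\cT\cup\{T^*\})$ is admissible, with the same set $Z$ in (d). This contradicts minimality and proves the claim.

Let $Y_1,Y_2,\dots$ be the components of $H[Y]$ and put $N:=N_Y(W\setminus Y)$. A path of length at most $1$ starting in $Y_i\setminus N$ cannot leave $Y_i$. Thus the non-empty sets among $W\setminus Y$ and the $Y_i\setminus N$ form a separated family. By (a) and the claim, each has mass at most $3M/4$. By (c) and (d), the mass left out is
\[
	\nu(N)\le\alpha M+(h-1)hb\le h^2b.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Separator}]
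Let $\psi(x):=x+\min\{x,x^{5/6}\}$. The quotient $\psi(x)/x$ is non-increasing and takes values in $[1,2]$. Choose a separated family maximizing $\sum_S\psi(\nu(S))$. Comparison with the family $\{W\}$ shows that its total mass is at least $\nu(W)/2$.

Suppose that some member $S$ has mass $M>M_h$. Apply Lemma~\ref{lem:Balanced} to the restriction of $\nu$ to $S$, and replace $S$ by its non-empty intersections with the resulting sets. The family remains separated. For $x\le3M/4$, we have $\psi(x)\ge x\,(1+\frac{26}{25}M^{-1/6})$. So the new members contribute at least
\[
	\big(M-12h^2M^{2/3}\big)\Big(1+\frac{26}{25}M^{-1/6}\Big)\ge\psi(M)+\frac{M^{5/6}}{25}-24h^2M^{2/3}>\psi(M),
\]
because $M^{1/6}>600h^2$. This contradicts maximality.
\end{proof}

\end{document}
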